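\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\Tf}{\mathfrak{T}}
\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\Nf}{\mathfrak{N}}
\newcommand{\Lf}{\mathfrak{L}}
\newcommand{\Cs}{\mathsf{C}}
\newcommand{\cris}{{\rm cris}}

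\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[The image of the crystalline coefficient space]{The image of the crystalline coefficient space for arbitrary Hodge--Tate weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hellmann showed that the coefficient space of Kisin modules covers the flat deformation space of a mod $p$ Galois representation of a $p$-adic field, and that this deformation space is topologically flat. We extend both statements from the Hodge--Tate weights $\{0,1\}$ to an arbitrary interval of weights, with no condition on the prime, the field or the dimension. In particular every torsion crystalline representation over a finite field has a crystalline lift of the same dimension with weights in the same interval.
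\end{abstract}
\maketitle

\section{Introduction}

There are two ways to impose the condition of being crystalline on the deformations of a mod $p$ Galois representation of a $p$-adic field. Following Ramakrishna \cite{Rama}, one may ask that a deformation be \emph{torsion crystalline}, i.e.\ a quotient of two lattices in a crystalline representation with Hodge--Tate weights in a fixed interval $[0,h]$. This is a deformation condition, and it defines a ring $R^h$. Following Kisin \cite{KisPst}, one may instead take the Zariski closure $\Spec R^\cris$ of the crystalline lifts with weights in $[0,h]$. The second ring is the one used in modularity lifting, but its definition does not tell which points it has in characteristic $p$. By a theorem of Liu \cite{Liu} the two spaces have the same points in characteristic $0$.

For $h=1$ the ring $R^h$ is, up to a Tate twist, the flat deformation ring. In this case, and for odd $p$, Hellmann \cite{Hel} proved that the coefficient space of Kisin \cite{KisFlat} and Pappas--Rapoport \cite{PR} maps onto $\Spec R^h$ and has dense generic fiber. So the two spaces also have the same points in characteristic $p$. Our main result gives this for every $h$.

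Let $p$ be any prime and $K$ any finite extension of $\Q_p$. Let $\Ocal$ be the ring of integers of a finite extension of $\Q_p$ containing the conjugates of $K$, and let $\F$ be its residue field. Let $\bar\rho:G_K\to\GL_d(\F)$ be torsion crystalline with weights in $[0,h]$, and let $\rho$ be its universal framed deformation over $R^h$. We write $C_{h,K}(\rho)$ for the coefficient space of Kisin modules of height $\le h$ and $C^\cris_{h,K}(\rho)$ for the closure of its generic fiber.

\begin{theo}\label{intromain}
For every $h\ge0$ the morphism $C^\cris_{h,K}(\rho)\to\Spec R^h$ is topologically surjective.
\end{theo}

\begin{cor}
The ring $R^h$ is topologically flat, and $(R^h)_{\rm red}=R^\cris$.
\end{cor}

For general $h$ it is not even obvious that $R^\cris$ is non-zero. Most of the work goes into the following statement.

\begin{theo}\label{introlift}
The representation $\bar\rho$ has a crystalline lift $G_K\to\GL_d(\Ocal)$ with Hodge--Tate weights in $[0,h]$.
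\end{theo}

Besides \cite{Hel}, the closest earlier results concern unramified $K$ and small weights. For $h\le p-2$ the theorems follow from Fontaine--Laffaille theory \cite{FL}, and for $h\le p$ Bartlett \cite{Bar1,Bar2} lifts mod $p$ Kisin modules under additional hypotheses. Emerton and Gee \cite{EG} proved that every mod $p$ representation has some crystalline lift, but their construction does not keep the weights in a given interval. Recently Min \cite{Min2} defined a prismatic variant of $R^h$ and identified it with $R^\cris$ up to $p$-power torsion. Our proof shows that this torsion is nilpotent (Remark \ref{remmin}). We do not prescribe the individual weights of the lift; for that problem see \cite{BGK}. Theorem \ref{intromain} has no scheme theoretic version, already for $h=1$ (Remark \ref{remnonred}).

For $h=1$ the coefficient space is smoothly equivalent to a local model. This is not available for larger $h$, and we do not try to lift a given Kisin module. Among all effective mod $p$ prismatic $F$-crystals belonging to $\bar\rho$ we choose one whose elementary divisors are lexicographically smallest, and we prove that it is unobstructed. By a duality statement, an obstruction would produce a smaller and a larger crystal whose elementary divisors contradict this choice.

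The use of extremal models goes back to Raynaud \cite{Ray} and Caruso--Liu \cite{CL}, who order them by inclusion. The duality was suggested by the work of Bhatt and Lurie for $K=\Q_p$ (see \cite[\S3]{BL} and \cite{Bha}); we prove what we need directly for all $K$. The deformation problem is set up in the manner of the displays of \cite{BP}.

\section{Notations}

Let $k$ be the residue field of $K$ and $W=W(k)$. Fix a uniformizer $\pi$ with minimal polynomial $E=E(u)\in W[u]$ of degree $e$, and a compatible system $\pi^\flat$ of $p$-power roots of $\pi$. These roots generate $K_\infty$. We write $\mathbf C$ for the completed algebraic closure of $K$ and $\varpi$ for a uniformizer of $\Ocal$. The cyclotomic character has Hodge--Tate weight $-1$. Thus $V$ is torsion crystalline with weights in $[0,1]$ if and only if $V(1)$ is flat.

Let $R^\square$ be the framed deformation ring of $\bar\rho$ over $\Ocal$. The finite $\Z_p[G_K]$-modules that are torsion crystalline with weights in $[0,h]$ are stable under submodules, quotients and direct sums. Hence they define a quotient $R^h$ of $R^\square$. For a Hodge type $\nu$ let $R^\nu$ be the reduced $\Ocal$-flat quotient of $R^\square$ whose $\bar\Q_p$-points are the crystalline lifts of type $\nu$ (see \cite{KisPst}). Then $\Spec R^\cris$ is the reduced union of the $\Spec R^\nu$ for the finitely many $\nu$ with entries in $[0,h]$. It is a closed subscheme of $\Spec R^h$. Liu's theorem \cite{Liu} says that a lattice $\Lambda$ is crystalline with weights in $[0,h]$ if all $\Lambda/p^n\Lambda$ are torsion crystalline with weights in $[0,h]$. Therefore
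\begin{equation}\label{liu}
\Spec R^h[1/p]\subset\Spec R^\cris\quad\text{as sets.}
\end{equation}

Let $\Sf=W[[u]]$ with the Frobenius $\phi(u)=u^p$. For a finite $\Z_p$-algebra $A$, a subscript $A$ denotes $\otimes_{\Z_p}A$, and $\phi$ is extended $A$-linearly. The ring $\Sf_\Ocal$ is a product of copies of $\Ocal[[u]]$, which we call its \emph{components}. They are permuted by $\phi$. We put $S=\Sf_\F=k_\F[[u]]$. A Kisin module $\Mf$ has \emph{height $\le h$} if $E^h\Mf\subset\Phi(\phi^*\Mf)\subset\Mf$. The coefficient space $C_{h,K}(\rho)$ is the projective $R^h$-scheme algebraizing the formal scheme of locally free Kisin modules of height $\le h$ in the \'etale $\phi$-module of $\rho|_{G_{K_\infty}}$ (see \cite{PR}, \cite[\S1]{KisPst}).

Let $\Sf^\bullet$ be the \v Cech nerve of the prism $(\Sf,(E))$ in the absolute prismatic site of $\Ocal_K$. So $\Sf^n$ is the $(p,E)$-complete $\delta$-ring obtained from $W[[u_0,\dots,u_n]]$ by adjoining
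\[z_i=(u_i-u_0)/E(u_0),\qquad 1\le i\le n.\]
We regard it as an $\Sf$-algebra by $u=u_0$. Its structure is described in \cite[\S2]{MW}.

\begin{prop}\label{pd}
The sequence $(p,E)$ is regular in $\Sf^n$, and $\Sf^n/E$ is the $p$-completed divided power polynomial ring over $\Ocal_K$ in $z_1,\dots,z_n$. In this ring $\delta^r(z_i)\in\Z_p^\times z_i^{[p^r]}$. Modulo $E$ the coface map $d^0$ sends $z_i$ to $(z_{i+1}-z_1)/(1+E'(\pi)z_1)$. The other coface maps renumber the variables.
\end{prop}

For $j\in\Z_{\ge0}^n$ write $j_i=\sum_rj_{i,r}p^r$ in base $p$, and put $|j|=\sum_i j_i$ and $z^{\{j\}}=\prod_{i,r}\delta^r(z_i)^{j_{i,r}}$. Modulo $E$ this is a unit times the divided power $z^{[j]}$. Hence every element of $\Sf^n$ has a unique expansion $\sum a_jz^{\{j\}}$ with $a_j\in\Sf$ tending to $0$ in the $(p,u)$-adic topology.

Put $S^n=\Sf^n_\F$. In this ring $u_i=u(1+u^{e-1}z_i)$, and the second factor is a unit because $z_i$ is nilpotent modulo $u$. So the ideals $u^mS^\bullet$ are cosimplicial, and all the structure maps $S\to S^n$ are flat. A \emph{crystal} is a finitely generated $S$-module with a descent datum relative to $S^\bullet$. No Frobenius is included in this notion. Crystals form an abelian category, on which $\phi^*$ is exact.

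We use the following results of Bhatt and Scholze \cite[Corollary 3.7, Theorems 1.2, 1.3]{BS}. For the version of (i) with coefficients see also \cite[Theorem 1.1]{Min1}, and for the weights see \cite{KisCr}.

\begin{theo}\label{BS}
{\rm(i)} There is an exact equivalence $V\mapsto M(V)$ from $\F$-representations of $G_K$ to \'etale $\phi$-modules over $S[1/u]$ with a $\phi$-equivariant descent datum relative to $S^\bullet[1/u]$.

{\rm(ii)} Lattices in crystalline representations with weights in $[0,h]$ are equivalent to finite free Kisin modules of height $\le h$ with a $\phi$-equivariant descent datum relative to $\Sf^\bullet$. This is compatible with {\rm(i)} under reduction.
\end{theo}

If $\Nf$ is an $S$-lattice in an \'etale $\phi$-module $M$, we identify $\phi^*\Nf$ with the lattice $\Phi(\phi^*\Nf)\subset M$. Let $u^{\lambda_{\kappa,i}}$ be the elementary divisors of $\phi^*\Nf$ with respect to $\Nf$, where $\kappa$ runs over the components, and put $\deg\Nf=\sum_{\kappa,i}\lambda_{\kappa,i}$. As $\phi^*$ multiplies colengths by $p$, we have
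\begin{equation}\label{deg}
\deg\Nf_1=\deg\Nf+(p-1)\dim_\F(\Nf/\Nf_1)\qquad\text{for lattices }\Nf_1\subset\Nf.
\end{equation}
A lattice in $M(V)$ is \emph{horizontal} if the descent datum makes it a crystal. A \emph{model} of $V$ is a horizontal lattice $\Mf$ with $\phi^*\Mf\subset\Mf$. It has height $\le h$ if $u^{eh}\Mf\subset\phi^*\Mf$.

\begin{lem}\label{models}
{\rm(i)} A model of $V$ of height $\le h$ induces such a model on every subrepresentation, by intersection, and on every quotient, by projection.

{\rm(ii)} If $V$ is torsion crystalline with weights in $[0,h]$, it has a model of height $\le h$.

{\rm(iii)} Every chain of models of height $\le h$ is finite. If there is such a model, there is a largest one, $\Mf^{\max}(V)$. It is functorial and left exact in $V$.
\end{lem}

\begin{proof}
Part (i) follows from the flatness of $\phi$ and of $S\to S^1$. In (ii), $V$ is a quotient of the reduction of a crystalline $\Ocal$-lattice with weights in $[0,h]$, so Theorem \ref{BS} and (i) apply.

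The degree of a model of height $\le h$ is bounded on both sides, so chains are finite by \eqref{deg}. If $f:V\to V'$ is a morphism and $\Mf,\Mf'$ are models of height $\le h$, then so is $f(\Mf)+\Mf'$, being the image of $\Mf\oplus\Mf'$. This gives existence and functoriality of $\Mf^{\max}$. Left exactness then follows from (i).
\end{proof}

Finally we recall what we need from \cite[Propositions 2.7.8, 4.8.10, Theorem 4.8.12]{EG}. It is only used in Section 6.

\begin{theo}\label{EG}
There is a stack $\Xcal_d$ over $\Spf\Ocal$ whose points in a finitely generated $\F$-algebra $B$ are the projective \'etale $(\phi,G_K)$-modules of rank $d$ over $\mathbf C^\flat\widehat\otimes_{\F_p}B$. For finite $B$ these are equivalent to $G_K$-representations over $B$. For each Hodge type $\nu$ there is a closed substack $\Xcal_d^\nu$. Its points over finite fields are the representations that have a crystalline lift of type $\nu$ after extension of scalars, and at these points the rings $R^\nu$ are versal.
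\end{theo}

\section{The image of the crystalline coefficient space}

By Lemma \ref{models}(ii), Theorem \ref{introlift} is a special case of the first of the next two theorems.

\begin{theo}\label{lift}
Let $V$ be a $d$-dimensional $\F$-representation of $G_K$ that has a model of height $\le h$. Then $V$ is the reduction of a crystalline representation $G_K\to\GL_d(\Ocal)$ with Hodge--Tate weights in $[0,h]$.
\end{theo}

\begin{theo}\label{main}
Let $\bar\rho$ be torsion crystalline with weights in $[0,h]$. Then $C^\cris_{h,K}(\rho)\to\Spec R^h$ is topologically surjective.
\end{theo}

The proofs occupy Sections 4--6. Here we draw some consequences.

\begin{cor}\label{topflat}
The generic fiber is dense in $\Spec R^h$, and $(R^h)_{\rm red}=R^\cris$.
\end{cor}

\begin{proof}
The generic fiber of $C^\cris_{h,K}(\rho)$ is dense by definition, so the first claim follows from Theorem \ref{main}. The second then follows from \eqref{liu}.
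\end{proof}

\begin{cor}\label{subquot}
Suppose that an $\F$-representation $V$ has a crystalline lift with weights in $[a,b]$ over some finite extension of $\Ocal$. Then every subquotient of $V$ has a crystalline lift with weights in $[a,b]$ over $\Ocal$ itself.
\end{cor}

\begin{proof}
After a twist $a=0$. The subquotients are then torsion crystalline with weights in $[0,b]$, and Theorem \ref{introlift} applies.
\end{proof}

By \cite[Theorem 6.4.4]{EG} the hypothesis always holds for some interval. For example, every $G_{\Q_p}\to\GL_d(\F)$ has a crystalline lift to $\GL_d(W(\F))$. Compare \cite{Luo} for lifts to the Witt vectors over arbitrary local fields.

\begin{rem}\label{remmin}
The formation of $R^h$ and $C^\cris_{h,K}(\rho)$ commutes with finite extensions of the coefficients. Hence Theorem \ref{main} and Corollary \ref{topflat} hold over $W(\F)$ for any finite field $\F$ of characteristic $p$. They also hold for the unframed ring when it exists, as the framed ring is formally smooth over it.

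The ring of \cite{Min2} parametrizes the lifts that come from a finitely generated prismatic $F$-crystal of height $\le h$, and it is shown there that its flat quotient is $R^\cris$. In characteristic $p$ our proof uses only the existence of models (see Proposition \ref{arc}). So the reduced quotient of that ring is $R^\cris$ as well.
\end{rem}

\begin{rem}\label{remnonred}
Nilpotent elements do occur. Let $p>2$, $K=\Q_p(\mu_p)$, $h=d=1$, and let $\bar\rho$ be trivial. A Kisin module of height $\le1$ for $\bar\rho$ has Frobenius $u^s$ times a unit, with $p-1\mid s$ and $0\le s\le e=p-1$. In any deformation of it the Frobenius is therefore a unit or $E$ times a unit. The corresponding character is unramified, or unramified times the inverse cyclotomic character; over Artinian rings this uses \cite[Theorem 3.4.3]{Bre}. So the scheme theoretic image of all of $C_{1,K}(\rho)$ is given by
\[R^\cris\cong\Ocal[[x,y]]/(y(y-p)),\]
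whose special fiber has a tangent space of dimension $2$. But the Kummer class of every unit defines a flat deformation over $\F[\epsilon]$. Hence the tangent space of $R^1/\varpi$ has dimension at least $\dim_{\F_p}\Ocal_K^\times/(\Ocal_K^\times)^p=p>2$.
\end{rem}

\section{Cohomology of crystals}

For a crystal $N$ let $\Cs(N)=N\otimes_SS^\bullet$ be the associated cosimplicial module and $H^i(N)$ its cohomology. The functor $\Cs$ is exact. Euler characteristics $\chi$ and duals $(-)^\vee$ are taken over $\F$.

Put $\alpha=1$ if $e=1$ and $\alpha=0$ otherwise. By Proposition \ref{pd}, $S^\bullet/u$ is the cobar construction of the group scheme $\Gamma=\Spec k_\F\langle z\rangle$ with group law $z+z'+\alpha zz'$. Here $k_\F\langle z\rangle$ is the divided power algebra. So a crystal $N$ killed by $u$ is a representation of $\Gamma$. The invariant derivation $(1+\alpha z)\partial_z$ of $k_\F\langle z\rangle$ is surjective with kernel $k_\F$. Tensoring this resolution with $N$ gives
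\begin{equation}\label{sen}
\Cs(N)\simeq[N\xrightarrow{\ \Theta\ }N]\qquad(uN=0),
\end{equation}
where $\Theta$ is the action of the tangent vector $\partial_z$ (cf.\ \cite[\S3.5]{BL}, \cite{MW}). Applying this also to the dual representation, and using the trace $k_\F\to\F$, we get a natural isomorphism
\begin{equation}\label{dual0}
H^1(N)^\vee=\Hom(N,S/u)\qquad(uN=0),
\end{equation}
with $\Hom$ taken in crystals.

By d\'evissage, a crystal of finite length has finite cohomology, concentrated in degrees $0$ and $1$, and $\chi=0$. For any crystal it follows that $H^i(N)=\varprojlim_t H^i(N/u^tN)$. Thus $H^1$ is a right exact functor with values in profinite $\F$-vector spaces.

Our aim is to describe the dual of $H^1$ together with the effect of Frobenius on it. We begin with the image of Frobenius. Similar generators are used in \cite{AKN}. Put $P^n=W[u_0,\dots,u_n]$.

\begin{lem}\label{frobimage}
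The linearized Frobenius $\Sf^n\otimes_{P^n,\phi}P^n\to\Sf^n$ is injective. Its image $\Tf^n_\circ$ consists of the series $\sum a_jE^{|j|}z^{\{j\}}$ with $a_j\in\Sf$ tending to $0$.
\end{lem}

\begin{proof}
Let $D\subset\Sf^n$ be the $\Sf$-algebra generated by all $\delta^r(z_i)$, and give $\delta^r(z_i)$ the weight $p^r$. Over $\Frac\Sf$ this element is a polynomial of degree $\le p^r$ in $u_i$. The $z^{\{j\}}$ with $|j|\le w$ are linearly independent, and there are as many of them as there are monomials of degree $\le w$ in $u_1,\dots,u_n$. Hence $D\otimes_\Sf\Frac\Sf$ is the polynomial ring in $u_1,\dots,u_n$, and the expansion of a monomial of weight $w$ in the $\delta^r(z_i)$ involves only the $z^{\{j\}}$ with $|j|\le w$. If $D'$ denotes the $\Sf$-algebra generated by the elements $f_{i,r}=E^{p^r}\delta^r(z_i)$, we conclude that
\[D=\bigoplus\nolimits_j\Sf\,z^{\{j\}},\qquad D'=\bigoplus\nolimits_j\Sf\,E^{|j|}z^{\{j\}}.\]

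The map $D\otimes_{P^n,\phi}P^n\to D$ is injective, since $\phi$ is finite free on $P^n$ and the corresponding map for $D\otimes_\Sf\Frac\Sf$ is bijective. Its image is generated over $\Sf[u_1,\dots,u_n]$ by the elements $y_{i,r}=\phi(\delta^r(z_i))$. We have $f_{i,0}=u_i-u$, and the rule $\delta(ab)=\delta(a)\phi(b)+a^p\delta(b)$ gives
\[f_{i,r+1}=\delta(f_{i,r})-\delta(E^{p^r})\,y_{i,r}.\]
Now $\delta(E)$ is a unit, $\delta(E^{p^r})\in(p,u)$ for $r\ge1$, and $\delta(y_{i,r})=y_{i,r+1}$. By induction on $r$,
\[f_{i,r+1}\in\Sf^\times y_{i,r}+\Sf[u_i,y_{i,0},\dots,y_{i,r-1}].\]
So the image is $D'$. The lemma follows by $(p,u)$-adic completion.
\end{proof}

The closure of $\Tf^\bullet_\circ$ is a cosimplicial subring $\Tf^\bullet\subset\Sf^\bullet$ containing $\phi(\Sf^\bullet)$. For $A=\Ocal$ or $A=\Ocal/\varpi^a$ we have
\begin{equation}\label{T}
\Tf^n_A=\prod\nolimits_j\Sf_A\,E^{|j|}z^{\{j\}}\subset\Sf^n_A.
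\end{equation}
Put $T=\Tf^\bullet_\F$ and $T_m=T\cap u^mS^\bullet$. Then $\gr^mT=T_m/T_{m+1}$ is the submodule of $\gr^mS^\bullet=u^mS^\bullet/u^{m+1}S^\bullet$ spanned by the $u^mz^{[j]}$ with $e|j|\le m$.

\begin{lem}\label{graded}
For $0\le m<e$ the cosimplicial module $\gr^mT$ is constant with value $k_\F$. For $m\ge e$ the inclusion $\gr^mT\to\gr^mS^\bullet$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
In $\gr^mS^\bullet$ we have $d^0(u^m)=u^m(1+\alpha z_1)^m$. If $m<e$, then $m=0$ or $\alpha=0$, which proves the first claim.

Let $m\ge e$, and let $\Fil^r\subset\gr^mS^\bullet$ be spanned by the $u^mz^{[j]}$ with $|j|\ge r$. By Proposition \ref{pd} these are subcomplexes. For $s=\lfloor m/e\rfloor+1\ge2$ we have
\[\gr^mS^\bullet=\gr^mT\oplus\Fil^s\]
as complexes. The complex $\bigoplus_r\Fil^r/\Fil^{r+1}$ is the cobar complex of the trivial representation for the group law $z+z'$. By \eqref{sen}, for this group law, its cohomology is spanned by $1$ and $z$. So $\Fil^2/\Fil^s$ is acyclic, and $\gr^mT$ is quasi-isomorphic to $\Fil^0/\Fil^2$. The normalized complex of the latter is $[k_\F\xrightarrow{\alpha m}k_\F]$. By \eqref{sen} the same complex computes the cohomology of $\gr^mS^\bullet$. Comparing dimensions shows that the complement $\Fil^s$ is acyclic.
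\end{proof}

Let $N$ be a crystal without $u$-torsion; we call such crystals \emph{torsion free}. The descent datum of $\phi^*N$ is defined over $T$. So we have a cosimplicial submodule
\[\Cs'(N)=\phi^*N\otimes_ST\subset\Cs(\phi^*N),\]
and the natural semilinear map $\Cs(N)\to\Cs(\phi^*N)$ factors through a map $\phi:\Cs(N)\to\Cs'(N)$. For a subcrystal $N'\subset\phi^*N$ of finite colength put
\[\Cs'(N,N')=\Cs'(N)\cap\Cs(N').\]

\begin{lem}\label{compare}
{\rm(i)} The complex $\Cs'(N,N')$ has no cohomology in degrees $\ge2$. If $N'\subset u^e\phi^*N$, then $\Cs'(N,N')\to\Cs(N')$ is a quasi-isomorphism.

{\rm(ii)} The map $\phi$ induces isomorphisms $H^1(N/u^tN)\cong H^1(\Cs'(N)/u^{pt})$ for all $t\geq 1$, and $H^1(N)\cong H^1(\Cs'(N))$.
\end{lem}

\begin{proof}
(i) Filter both complexes by their intersections with the $u^m\Cs(\phi^*N)$. Both filtrations are complete. As $\gr^0T$ is constant, $\Gamma$ acts trivially on $\phi^*N/u$. Let $V_m\subset\phi^*N/u$ be the image of $\phi^*N\cap u^{-m}N'$. Choosing in each component a basis of $\phi^*N$ adapted to $N'$, we see that the map on graded pieces is
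\begin{equation}\label{grpieces}
V_m\otimes_{k_\F}\gr^mT\longrightarrow V_m\otimes_{k_\F}\gr^mS^\bullet.
\end{equation}
By Lemma \ref{graded} both sides have finite cohomology, concentrated in degrees $0$ and $1$. If $N'\subset u^e\phi^*N$, then $V_m=0$ for $m<e$, so all the maps \eqref{grpieces} are quasi-isomorphisms.

(ii) Put $\bar N=N/u^tN$ and factor $\phi$ as
\[\Cs(\bar N)\longrightarrow\Cs(\bar N)\otimes_{P^\bullet,\phi}P^\bullet\longrightarrow\Cs'(N)/u^{pt}.\]
The first map is a quasi-isomorphism. Indeed, by d\'evissage we may replace $\bar N$ by a crystal $N_0$ killed by $u$. The target is then $\Cs(N_0)\otimes_{k,\phi}(k[u]/u^p)^{\otimes(\bullet+1)}$, where the second factor is a resolution of $k$, and the Eilenberg--Zilber theorem applies. By Lemma \ref{frobimage} and \eqref{T} the second map is in each degree the inclusion of a direct sum into the corresponding product, and it is bijective in degree $0$. So the composite is bijective on $H^0$ and injective on $H^1$.

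The target is $\Cs'(N)/\Cs'(u^tN)$, and it has no cohomology in degrees $\ge2$ by (i). We claim that its cohomology is finite with $\chi=0$. By \eqref{grpieces} the complex $\Cs'(N)/\Cs'(N,u^e\phi^*N)$ has Euler characteristic $e\dim_\F N/uN$, and this number does not change if $N$ is replaced by $u^tN$. By (i) the quotient
\[\Cs'(N,u^e\phi^*N)/\Cs'(u^tN,u^{e+pt}\phi^*N)\]
computes the cohomology of a crystal of finite length. This proves the claim. As $\chi(\Cs(\bar N))=0$ too, the map on $H^1$ is bijective. The last assertion follows in the limit over $t$.
\end{proof}

For torsion free $N$ we can now define
\[\psi_N:\ H^1(u^e\phi^*N)\xleftarrow{\ \cong\ }H^1(\Cs'(N,u^e\phi^*N))\longrightarrow H^1(\Cs'(N))\xrightarrow{\ \phi^{-1}\ }H^1(N).\]
This map is $\phi^{-1}$-semilinear over $k_\F$ and natural in $N$. Naturality for the inclusions $u^tN\subset N$ shows that it is continuous.

\begin{lem}\label{nonzero}
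The composite
\[H^1(u^{e+p-1}S)\to H^1(u^eS)\xrightarrow{\psi_S}H^1(S)\to H^1(S/u)\]
is surjective.
\end{lem}

\begin{proof}
Lemma \ref{compare} identifies it with $H^1(T_{e+p-1})\to H^1(T/u^pT)$. Define $Y$ by the exact sequence
\[0\to u^pT_{e-1}\to T_{e+p-1}\to T/u^pT\to Y\to0.\]
The first term is $\Cs'(uS,u^{e+p-1}S)$ and has no $H^2$. So it suffices to show that $H^1(Y)=0$.

The complex $Y$ is also the cokernel of the injection $u^pT/u^pT_{e-1}\to T/T_{e+p-1}$. By Lemma \ref{graded} it has no cohomology in degrees $\ge2$, and
\[\chi(Y)=\big(e-(e-1)\big)\dim_\F k_\F=\dim_\F k_\F.\]
It remains to see that $H^0(Y)=k_\F$. An element of $Y^0=S/u^p$ is a polynomial $b$ of degree $<p$, with coboundary $b(u+u^ez)-b(u)$. The coefficient of $z$ in it is $u^eb'(u)$. In an element of $u^pT+T_{e+p-1}$ the coefficient of $z$ is divisible by $u^{e+p-1}$. So $b$ is a cocycle only if $b'=0$, i.e.\ only if $b$ is constant.
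\end{proof}

\begin{prop}\label{duality}
There is a filtered union $J$ of crystals of finite length with the following properties.
\begin{enumerate}
\item[(i)] For torsion free $N$, the continuous dual of $H^1(N)$ is naturally $\Hom(N,J)$.
\item[(ii)] As an $S$-module, $J\cong S[1/u]/S$.
\item[(iii)] There is an isomorphism $\beta:u^eS\otimes_S\phi^*J\to J$ such that, if $f:N\to J$ corresponds to the linear form $\tau$, then $\beta\circ(1\otimes\phi^*f):u^e\phi^*N\to J$ corresponds to $\tau\circ\psi_N$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal A$ be the category of crystals of finite length that are quotients of torsion free crystals. It is stable under subobjects, quotients and sums. The contravariant functor $N\mapsto H^1(N)^\vee$ on $\mathcal A$ is left exact. As all objects have finite length, it is represented by a filtered union $J$ of objects of $\mathcal A$. This gives (i). By \eqref{dual0} and Yoneda's lemma, $J[u]=S/u$.

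The functor $N\mapsto N^\sharp=u^eS\otimes_S\phi^*N$ is exact and preserves $\mathcal A$. For $N=N_0/N_1$ in $\mathcal A$, with $N_0$ torsion free, the maps $\psi_{N_0}$ and $\psi_{N_1}$ induce $\psi_N:H^1(N^\sharp)\to H^1(N)$ by right exactness. This is independent of the presentation and natural in $N$. Indeed, given $N\to N'$ and torsion free covers $N_0,N_0'$, the crystal $N_0\times_{N'}N_0'$ is a torsion free cover of $N$ mapping to both. The transposes of the $\psi_N$ are natural maps $\Hom(N,J)\to\Hom(N^\sharp,J)$. They come from a morphism $\beta:J^\sharp\to J$, which satisfies the formula in (iii).

We show that $\beta$ is injective. The kernel of $u$ on $J^\sharp$ is
\[u^{e+p-1}S/u^{e+p}S\subset u^eS/u^{e+p}S=J[u]^\sharp,\]
which consists of one line in each component. By Lemma \ref{nonzero} and semilinearity, $\psi_{S/u}$ maps the image of the $H^1$ of each of these lines onto a component of $H^1(S/u)$. The linear form on $H^1(S/u)$ belonging to the inclusion $S/u\subset J$ is non-zero on every component. So $\beta$ is non-zero on each line, and hence injective.

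Each component of $J$ is a torsion $\F[[u]]$-module with one-dimensional socle. If one of them had finite length, choose one of minimal length $l\ge1$. Through $\beta$ it would contain a module of length $\ge pl$, which is absurd. This proves (ii). Finally $J^\sharp\cong S[1/u]/S$ as well, and an injective endomorphism of this module is bijective.
\end{proof}

\section{Proof of Theorem \ref{lift}}

For a lattice $\Nf$ in an \'etale $\phi$-module and an integer $y\ge0$ put
\[\ell_y(\Nf)=\dim_\F\Nf/(\Nf\cap u^{-y}\phi^*\Nf)=\sum\nolimits_{\kappa,i}\max(\lambda_{\kappa,i}-y,0),\]
and let $\ell(\Nf)=(\ell_y(\Nf))_{y\ge0}$. We compare two finitely supported sequences of non-negative integers at the largest index where they differ. This defines a well-ordering $\preceq$. It refines the termwise order and is compatible with addition and with deleting the first $e$ terms.

A model $\Mf$ of $V$ is called \emph{optimal} if $\ell(\Mf)\preceq\ell(\Nf)$ for all models $\Nf$ of $V$. A model has height $\le h$ if and only if $\ell_y=0$ for all $y\ge eh$. So if $V$ has a model of height $\le h$, then it has an optimal model, and that model has height $\le h$.

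\begin{lem}\label{ell}
{\rm(i)} Let $0\to M_1\to M\to M_2\to0$ be an exact sequence of \'etale $\phi$-modules and $\Lf\subset M$ a lattice. Put $\Lf_1=\Lf\cap M_1$ and let $\Lf_2$ be the image of $\Lf$ in $M_2$. Then $\ell_y(\Lf_1)+\ell_y(\Lf_2)\le\ell_y(\Lf)$ for all $y$.

{\rm(ii)} If $\Mf$ is an optimal model and $\Nf\subset\Mf$ is any horizontal lattice, then $\ell(\Mf)\preceq\ell(\Nf)$.
\end{lem}

\begin{proof}
Write $U(\Lf)=\Lf/(\Lf\cap u^{-y}\phi^*\Lf)$. Since $\phi^*\Lf_1=M_1\cap\phi^*\Lf$, the map $U(\Lf_1)\to U(\Lf)$ is injective. Its image is killed by the surjection $U(\Lf)\to U(\Lf_2)$. This proves (i).

For (ii) put $\widetilde\Nf=\sum_{n\ge0}(\phi^*)^n\Nf\subset\Mf$. This is a model, and $\widetilde\Nf=\Nf+\phi^*\widetilde\Nf$. Hence $U(\Nf)\to U(\widetilde\Nf)$ is surjective for every $y\ge0$, and $\ell(\Mf)\preceq\ell(\widetilde\Nf)\preceq\ell(\Nf)$.
\end{proof}

Let $\Mf$ be a model and consider the crystal $\Ecal=\End_S(\Mf)$. We regard $\phi^*\Ecal=\End_S(\phi^*\Mf)$ as a second horizontal lattice in $\Ecal[1/u]$, and we put
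\[\Ncal=\Cs'(\Ecal)\cap\Cs(\Ecal)=\Cs'(\Ecal,\Ecal\cap\phi^*\Ecal).\]
There are two maps from $\Ncal$ to $\Cs'(\Ecal)$: the inclusion, denoted $1$, and the restriction of $\phi:\Cs(\Ecal)\to\Cs'(\Ecal)$.

\begin{prop}\label{unobstructed}
We have $H^2(\Ncal)=0$. If $\Mf$ is optimal, then
\[1-\phi:H^1(\Ncal)\longrightarrow H^1(\Cs'(\Ecal))\]
is surjective.
\end{prop}

\begin{proof}
The first claim is Lemma \ref{compare}(i). Put $\Ecal_1=\Ecal\cap u^e\phi^*\Ecal$, so that $\Cs'(\Ecal,\Ecal_1)\subset\Ncal$. By Lemma \ref{compare}, the map induced by $1-\phi$ on the $H^1$ of this subcomplex is identified with
\[\psi-\iota:H^1(\Ecal_1)\longrightarrow H^1(\Ecal).\]
Here $\iota$ comes from $\Ecal_1\subset\Ecal$, and $\psi$ comes from $\Ecal_1\subset u^e\phi^*\Ecal$ and $\psi_\Ecal$. This is a continuous map of profinite vector spaces, so it suffices to show that a continuous linear form vanishing on its image is zero. By Proposition \ref{duality} such a form is a morphism $f:\Ecal\to J$ with
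\begin{equation}\label{feq}
f=\beta\circ(1\otimes\phi^*f)\quad\text{on }\Ecal_1.
\end{equation}

We first rewrite \eqref{feq} in terms of matrices. Choose a basis of $\Mf$ and let $F$ be the matrix of $\Phi$. Then $\Ecal=M_d(S)$ and $\phi^*\Ecal=FM_d(S)F^{-1}$. Identify $J$, and hence $\phi^*J$, with $S[1/u]/S$. Then $\beta(u^e\otimes x)=cx$ for some $c\in S^\times$, and $f=\tr(X\,\cdot\,)$ modulo $S$ for some $X\in M_d(S[1/u])$. Put $F'=cu^{-e}F$. The right hand side of \eqref{feq} is $\tr(F'\phi(X)F^{-1}\,\cdot\,)$. The dual lattice of $\Ecal_1$ for the trace form is $M_d(S)+F'M_d(S)F^{-1}$, and \eqref{feq} says that $X-F'\phi(X)F^{-1}$ lies in it. That is,
\begin{equation}\label{XYZ}
XF-F'\phi(X)=YF+F'Z\qquad\text{for some }Y,Z\in M_d(S).
\end{equation}

Next consider the lattices
\[\Mf^-=\{x\in\Mf\mid Xx\in\Mf\},\qquad\Mf^+=\Mf+X\Mf\]
in $M=M(V)$. Let $\Mf^*$ be the dual crystal of $\Mf$. As $\Ecal=\Mf\otimes\Mf^*$, the map $f$ induces morphisms $\Mf\to\Mf\otimes J$ and $\Mf^*\to\Mf^*\otimes J$ compatible with the descent data. Their kernels are $\Mf^-$ and the dual lattice of $\Mf^+$. Hence $\Mf^-$ and $\Mf^+$ are horizontal.

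Let $M'$ be the module $M$ with the Frobenius $cu^{-e}\Phi$. The invariant $\ell_y$ of a lattice in $M'$ is the invariant $\ell_{y+e}$ of the same lattice in $M$. Define
\[\Lf=\{(x'+Xx,\,x)\mid x',x\in\Mf\}\subset M'\oplus M.\]
In the evident basis of $\Lf$, the Frobenius has the matrix
\[\begin{pmatrix}F'&F'\phi(X)-XF\\0&F\end{pmatrix}=\begin{pmatrix}1&-Y\\0&1\end{pmatrix}\begin{pmatrix}F'&0\\0&F\end{pmatrix}\begin{pmatrix}1&-Z\\0&1\end{pmatrix},\]
by \eqref{XYZ}. It follows that $\ell_y(\Lf)=\ell_{y+e}(\Mf)+\ell_y(\Mf)$ and that $\phi^*\Lf\subset u^{-e}\Lf$. The intersection of $\Lf$ with the summand $M$ is $\Mf^-$, and its projection to $M'$ is $\Mf^+$. Projecting the inclusion $\phi^*\Lf\subset u^{-e}\Lf$ to $M'$ gives $\phi^*\Mf^+\subset\Mf^+$ in $M$. So $\Mf^+$ is a model. Lemma \ref{ell}(i) yields
\begin{equation}\label{key}
\ell_y(\Mf^-)+\ell_{y+e}(\Mf^+)\le\ell_y(\Mf)+\ell_{y+e}(\Mf)\qquad\text{for all }y\ge0,
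\end{equation}
where all four invariants are computed in $M$.

Now we use that $\Mf$ is optimal. It gives $(\ell_{y+e}(\Mf))_{y\ge0}\preceq(\ell_{y+e}(\Mf^+))_{y\ge0}$, and Lemma \ref{ell}(ii) gives $\ell(\Mf)\preceq\ell(\Mf^-)$. By \eqref{key} both are equalities. In particular
\[\deg\Mf^-\le\ell_0(\Mf^-)=\ell_0(\Mf)=\deg\Mf.\]
By \eqref{deg} this forces $\Mf^-=\Mf$. Hence $X\in M_d(S)$ and $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
Let $\Mf$ be an optimal model of $V$. It has height $\le h$. Choose a basis $\underline b$ of $\Mf$ such that $\underline b\,\bar\mu$ is a basis of $\phi^*\Mf$, where $\bar\mu=\diag(u^{\lambda_{\kappa,1}},\dots,u^{\lambda_{\kappa,d}})$ in the component $\kappa$. The matrix of $\Phi$ is then $\bar\mu\bar Q$ with $\bar Q\in\GL_d(S)$.

We lift $\bar\mu$ as follows. In the component $\kappa$ write $E=(u-\pi_1)\cdots(u-\pi_e)$ with $\pi_t\in\Ocal$, and extend the sequence of roots by $\pi_{t+e}=\pi_t$. Put
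\[q_m=(u-\pi_1)\cdots(u-\pi_m),\qquad\mu=\diag(q_{\lambda_{\kappa,1}},\dots,q_{\lambda_{\kappa,d}}).\]
This defines $\mu\in M_d(\Sf_\Ocal)$, and $E^h\mu^{-1}$ is integral since $q_{eh}=E^h$. A subscript $i$ or $ij$ on a matrix will denote its pullback along the corresponding vertex or edge. The matrices $\mu_i\mu_0^{-1}$ lie in $\GL_d(\Sf^n_\Ocal)$, because $(u_i-\pi_t)/(u-\pi_t)=1+z_iE/(u-\pi_t)$ is a unit. Hence for $A=\Ocal/\varpi^a$ the rings
\[\Pcal^n(A)=\{H\in M_d(\Tf^n_A)\mid\mu_0H\mu_0^{-1}\in M_d(\Sf^n_A)\}\]
form a cosimplicial ring. The conjugate is formed over $\Sf^n_A[1/u]$. Writing endomorphisms in the basis $\underline b\,\bar\mu$ identifies $M_d(\Tf^n_\F)$ with $\Cs'(\Ecal)^n$ and $\Pcal^n(\F)$ with $\Ncal^n$.

The condition defining $\Pcal^n(A)$ asks that each entry of $H$ be divisible in $\Sf^n_A$ by a certain polynomial $q$, which in each component is $1$ or a quotient $q_m/q_{m'}$ with $m>m'$. By the periodicity of the $\pi_t$, for each $r\geq 0$ one of the monic polynomials $q$ and $E^r$ divides the other. So by \eqref{T} the admissible entries form the module
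\[\prod\nolimits_j\Sf_A\cdot{\rm lcm}(q,E^{|j|})\,z^{\{j\}}.\]
Consequently, for $A'=\Ocal/\varpi^{a+1}$ the sequence
\begin{equation}\label{smooth}
0\longrightarrow\Ncal^n\xrightarrow{\ \varpi^a\ }\Pcal^n(A')\longrightarrow\Pcal^n(A)\longrightarrow0
\end{equation}
is exact.

A $\phi$-equivariant descent datum on a free module with Frobenius matrix $F$ is an invertible matrix $G$ with $G_{02}=G_{01}G_{12}$ and $GF_1=F_0\phi(G)$. For $F=\mu Q$ we substitute $G=\mu_0H\mu_1^{-1}$. We therefore look for pairs $Q\in\GL_d(\Sf_A)$, $H\in\Pcal^1(A)^\times$ with
\begin{equation}\label{eqs}
H_{02}=H_{01}H_{12},\qquad H=Q_0\,\phi(\mu_0H\mu_1^{-1})\,Q_1^{-1}.
\end{equation}
The descent datum $\bar G$ of $\Mf$ gives a solution $(\bar Q,\bar H)$ over $\F$. Indeed $\bar H=\bar\mu_0^{-1}\bar G\bar\mu_1$ equals $\bar Q_0\phi(\bar G)\bar Q_1^{-1}$, and so lies in $\GL_d(\Tf^1_\F)$. Note that in $\Ncal$ and $\Cs'(\Ecal)$ the coface map $d^0$ is the one of matrices, followed by conjugation with $\bar H_{01}$.

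We show that a solution $(Q,H)$ over $A$ lifting $(\bar Q,\bar H)$ lifts to $A'$. By \eqref{smooth} there is a lift $\widetilde H\in\Pcal^1(A')^\times$ of $H$. Write
\[\widetilde H_{01}\widetilde H_{12}\widetilde H_{02}^{-1}=1+\varpi^ao.\]
Then $o$ is a $2$-cocycle of $\Ncal$. Replacing $\widetilde H$ by $(1+\varpi^ax)\widetilde H$ with $x\in\Ncal^1$ changes $o$ by $dx$. Since $H^2(\Ncal)=0$, we may assume that $\widetilde H$ satisfies the first equation of \eqref{eqs}.

Choose any lift $\widetilde Q$ of $Q$. The matrix $\widetilde Q_0\phi(\mu_0\widetilde H\mu_1^{-1})\widetilde Q_1^{-1}$ lies in $\GL_d(\Tf^1_{A'})$, lifts $H$, and also satisfies the first equation. So it equals $(1+\varpi^aw)\widetilde H$ for a $1$-cocycle $w$ of $\Cs'(\Ecal)$. Let $x$ be a $1$-cocycle of $\Ncal$ and let $v\in M_d(S)=\Cs'(\Ecal)^0$. Replacing $\widetilde H$ by $(1+\varpi^ax)\widetilde H$ and $\widetilde Q$ by $(1+\varpi^av)\widetilde Q$ preserves the first equation and changes $w$ into
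\[w-(1-\phi)x-dv.\]
By Proposition \ref{unobstructed} we can achieve $w=0$, which is the second equation.

In the limit over $a$ we obtain a free $\Sf_\Ocal$-module of rank $d$ with Frobenius matrix $\mu Q$ and a $\phi$-equivariant descent datum. It has height $\le h$, and its reduction is $\Mf$ with its descent datum. By Theorem \ref{BS} it corresponds to a crystalline $\Ocal$-lattice with weights in $[0,h]$ and with reduction $V$.
\end{proof}

\section{Proof of Theorem \ref{main}}

As in \cite[\S4]{Hel}, we test surjectivity with discrete valuation rings of characteristic $p$. Let $A=\F'[[t]]$, where $\F'$ is a finite extension of $\F$, and put $A_n=A/t^n$. Let $\xi:R^\square\to A$ be a local homomorphism of $\Ocal$-algebras and $V_n$ the induced representation over $A_n$. In the next three statements we assume that every $V_n$, viewed as an $\F$-representation, has a model of height $\le h$.

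For an $\F$-algebra $B$ let $S^n_B$ be the $u$-adic completion of $S^n\otimes_\F B$, and put $S_B=S^0_B$. The elements of $S^n_B$ are the series $\sum a_jz^{\{j\}}$ with $a_j\in S_B$ tending $u$-adically to $0$. The first lemma is the analogue of \cite[Propositions 4.3, 4.4]{Hel}.

\begin{lem}\label{free}
There is a free $S_A$-module $\Mf\subset\varprojlim M(V_n)$ of rank $d$ such that $\Mf/t^n\Mf$ is a model of $V_n$ of height $\le h$ for every $n$.
\end{lem}

\begin{proof}
Put $\Mf_n=\Mf^{\max}(V_n)$ and $\Mf=\varprojlim\Mf_n$. By Lemma \ref{models}(iii) the $\Mf_n$ are $A$-modules, and the sequences $0\to\Mf_{n-m}\xrightarrow{t^m}\Mf_n\to\Mf_m$ are exact. Hence
\[0\longrightarrow\Mf\xrightarrow{\ t^m\ }\Mf\longrightarrow\Mf_m\]
is exact. For fixed $m$ the images of the $\Mf_n$ in $\Mf_m$ form a descending chain of models of height $\le h$, which is stationary. By the Mittag-Leffler property $\Mf/t^m\Mf$ is the stable image, and so it is a model of height $\le h$.

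Now $\Mf$ is $t$-adically complete and has no $t$-torsion. Moreover $\Mf/t\Mf$ is an $S_{\F'}$-lattice in $M(V_1)$, hence free of rank $d$. So $\Mf$ is free of rank $d$ over $S_A$.
\end{proof}

\begin{lem}\label{spread}
There are a basis of $\Mf$ and a finitely generated $\F'$-subalgebra $B\subset A$ such that the Frobenius matrix $F$ and the matrix $u^{eh}F^{-1}$ have entries in $S_B$, and the descent matrix $G$ lies in $\GL_d(S^1_B)$.
\end{lem}

\begin{proof}
In any basis $F$ and $u^{eh}F^{-1}$ have entries in $S_A$. A matrix that is $u$-adically close enough to $F$ is $\phi$-conjugate to $F$ under $\GL_d(S_A)$, by \cite[Proposition 2.2]{PR}. So we may assume that the entries of $F$ are polynomials in $u$.

A priori $G$ has entries in $\varprojlim_nS^1_{A_n}$. The equation $GF_1=F_0\phi(G)$ shows that $u_1^{eh}G$ has entries in $\varprojlim_n\Tf^1_{A_n}$, which is contained in $S^1_A$ by \eqref{T}. As $u_1/u$ is a unit of $S^1$, it follows that $G$ has entries in $S^1_A$.

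Fix an integer $N>eh/(p-1)$. In each component $\det F$ is a power of $u$ times a unit, so its lowest coefficient lies in $A^\times$. Let $B$ be generated by the inverses of these coefficients, the coefficients of $F$, and the finitely many coefficients of $G$ modulo $u^N$. Then $F$ and $u^{eh}F^{-1}$ have entries in $S_B$. Choose $G^{(0)}\in M_d(S^1_B)$ congruent to $G$ modulo $u^N$, and put
\[G^{(r+1)}=F_0\,\phi(G^{(r)})\,F_1^{-1}\in M_d(S^1_B[1/u]).\]
If $G^{(r)}\equiv G$ modulo $u^m$ with $m\ge N$, then $G^{(r+1)}\equiv G$ modulo $u^{pm-eh}$, and $pm-eh>m$. So all coefficients of $G$ lie in $B$. Finally $G$ is invertible over $S^1_B$, as it is congruent to $1$ modulo $u$ and nilpotent elements.
\end{proof}

\begin{prop}\label{arc}
The homomorphism $\xi$ factors through $R^\cris$.
\end{prop}

\begin{proof}
Take $B$, $F$ and $G$ as in Lemma \ref{spread}. The identities $G_{02}=G_{01}G_{12}$ and $GF_1=F_0\phi(G)$ hold over $B$, since $B\subset A$. For $g\in G_K$ let $G_g$ be the image of $G$ under the map induced by the morphism of prisms
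\[\Sf^1\longrightarrow W(\Ocal_{\mathbf C}^\flat),\qquad u_0\mapsto[\pi^\flat],\quad u_1\mapsto g[\pi^\flat].\]
The image of each $z^{\{j\}}$ depends continuously on $g$, and hence so does $G_g$. So $F$ and the cocycle $(G_g)$ define an \'etale $(\phi,G_K)$-module over $\mathbf C^\flat\widehat\otimes_{\F_p}B$, i.e.\ a morphism $\Spec B\to\Xcal_d$. Over a finite $B$-algebra this construction is the \'etale realization, inverse to the functor of Theorem \ref{BS}(i). In particular the morphism pulls back to $V_n$ over $A_n$.

At each closed point of $\Spec B$, the specialization of $(F,G)$ is a model of height $\le h$ of the corresponding representation. Apply Theorem \ref{lift}, with $\Ocal$ replaced by an unramified extension. It shows that the point lies in one of the finitely many closed substacks $\Xcal^\nu_d$ with $\nu$ in $[0,h]$. As $B$ is a domain of finite type over $\F$, the whole morphism factors through one $\Xcal_d^\nu$.

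By versality, each $V_n$ is isomorphic as a deformation to one induced from $R^\nu$, after extending the residue field to $\F'$. The quotient $R^\nu$ of $R^\square$ is invariant under change of framing. So $\xi$ modulo $t^n$ factors through $R^\nu$ for every $n$, and hence so does $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The image of $C^\cris_{h,K}(\rho)$ is closed, by properness. It contains every crystalline lift with weights in $[0,h]$, because the Kisin module of such a lift is a point of the coefficient space with values in a flat $\Ocal$-algebra. So the image contains $\Spec R^\cris$, and it suffices to show that this closed subset is all of $\Spec R^h$.

It contains the closed point by Lemma \ref{models}(ii) and Theorem \ref{lift}. The complement of the closed point in $\Spec R^h$ is a Jacobson scheme, whose closed points are the primes $\mathfrak p$ with $\dim R^h/\mathfrak p=1$. So it is enough to treat these primes. If $p\notin\mathfrak p$, we apply \eqref{liu}. If $p\in\mathfrak p$, the normalization of $R^h/\mathfrak p$ is of the form $A=\F'[[t]]$. Each of the representations $V_n$ is then a quotient of a finite direct sum of copies of the representation over an Artinian quotient of $R^h$. It is therefore torsion crystalline with weights in $[0,h]$, and it has a model of height $\le h$ by Lemma \ref{models}(ii). Proposition \ref{arc} shows that $\mathfrak p\in\Spec R^\cris$.
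\end{proof}

\end{document}
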